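\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{construction}{Construction}[section]

\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\dE}{d_{\mathrm E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}

\title{Explicit Edit Codes with Redundancy Below $(2t-1)\log_q n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

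\begin{document}
\maketitle

\begin{abstract}
For all fixed $q\ge2$, $t\ge2$ and $\varepsilon>0$, we give $q$-ary codes of length $n$ that correct $t$ insertions, deletions and substitutions with redundancy at most $(2t-1-\beta_t+\varepsilon)\log_q n$, where $\beta_t>0$ depends only on $t$. The encoder and the decoder are deterministic and run in polynomial time. The best previous leading coefficients were $2t$ for efficient codes and $2t-1$ for arbitrary codes, even for binary deletions. For two edits our coefficient is $8/3+\varepsilon$, compared with $4$ and $3$, respectively. The construction cuts a word into blocks at sparse markers. An algebraic code handles the error patterns that preserve the markers. The other patterns are polynomially rarer, and we handle them by hashing followed by a locally computable coloring.
\end{abstract}

\section{Introduction}

Let $\cA=\{0,\ldots,q-1\}$, and call the insertion, deletion or substitution of one symbol an \emph{edit}. A code $\cC\subseteq\cA^n$ corrects $t$ edits if no word is within $t$ edits of two different codewords. Its redundancy is $n-\log_q|\cC|$. For fixed $q$ and $t$ the least possible redundancy has order $\log n$, and the problem is to find the coefficient of $\log_q n$.

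Packing shows that the coefficient is at least $t$, and Levenshtein's greedy argument \cite{lev} gives $2t$. En Gad \cite{engad} recently proved that codes with coefficient $2t-1$ exist for all $t\ge2$, and left open whether this is optimal. Xie and Chen \cite{xc} reached $2t$ in deterministic polynomial time over every alphabet, and asked for an efficient construction meeting En Gad's bound. We show that efficient codes can go strictly below that bound. Define
\[
\mu_t=\begin{cases}2,&t=2,\\ \text{the least prime larger than }(2t-2)!,&t\ge3,\end{cases}
\qquad\qquad
\beta_t=\frac1{1+(2t-3)\mu_t}.
\]

\begin{theorem}\label{thm:main}
Let $q\ge2$, $t\ge2$ and $\varepsilon>0$ be fixed. For every sufficiently large $n$ there is an injective map
\[
C:\cA^k\longrightarrow\cA^n,\qquad k\ge n-(2t-1-\beta_t+\varepsilon)\log_q n,
\]
whose image corrects $t$ edits. Both encoding and decoding are deterministic and take time $n^{O_{q,t,\varepsilon}(1)}$. In particular, two edits can be corrected with redundancy at most $(8/3+\varepsilon)\log_q n$.
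\end{theorem}

Here $\beta_2=1/3$ and $\beta_3=1/88$, and Bertrand's postulate gives $\beta_t\ge1/(2t)!$ in general. For every $t\ge2$, the theorem therefore enlarges the best known $t$-edit and $t$-deletion codes by a power of $n$, even if efficiency is ignored.

\subsection{Related literature}

\paragraph{Deletion codes.}
A single binary deletion is corrected with redundancy $\log_2n+O(1)$ by the Varshamov--Tenengolts codes \cite{lev}. Brakensiek, Guruswami and Zbarsky \cite{bgz} gave efficient codes with logarithmic redundancy for every fixed $t$. Later work brought the coefficient down to $O(t)$ \cite{cjlw,sb,sgb}, and Guruswami and H{\aa}stad \cite{gh} obtained the coefficient $4$ for two deletions. On the existential side, Alon, Bourla, Graham, He and Kravitz \cite{abghk} gained a logarithmic factor in size over the greedy bound, before En Gad \cite{engad} gained a factor $n^{1-o(1)}$.

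We borrow two standard devices from this literature. One is to cut a word at occurrences of a pattern and to protect hashes of the pieces by an algebraic code \cite{bgz,sb}. The other is to make the word typical by adding a pseudorandom mask \cite{cjlw}.

\paragraph{Edit codes.}
Li, Gabrys and Farnoud \cite{lgf} used local graph coloring to obtain efficient $q$-ary codes with coefficient $4t$. Three recent papers reach $2t$. Xie and Chen \cite{xc}, and Bui, Wang, Hagiwara and Vu \cite{bwhv} in the binary case, have redundancy $2t\log_qn+O(\log\log n)$. Both let the choice among many valid seeds carry message symbols, and Section~\ref{sec:code} is an application of their idea. Gabrys, Singhvi and Yaakobi \cite{gsy} achieve $2t\log_2n+O(1)$ for binary words.

The closest work to our analysis is \cite{engad}. It hashes the substring counts of a repeat-free word by a random linear map, and it two-colors the graph of remaining collisions after discarding the components with odd cycles. The linear hash, the coloring of remaining collisions, and the union bound over overlapping, linearly independent differences all come from that paper. We replace its global two-coloring by a local rule, and we combine it with an algebraic code.

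\paragraph{Substitution codes.}
In the Hamming metric, $2t-1$ is the coefficient in Varshamov's bound \cite{var}. Yekhanin and Dumer \cite{yd} improved it over every alphabet, and Yekhanin \cite{yek} recently reached $2t-2$. For $t\ge3$ we use the codes of \cite{yd}, over a field whose size is a power of $n$. For $t=2$ we use a code whose parity-check columns are points of a quintic del Pezzo surface. The evaluation codes of such surfaces were studied in \cite{dp}. We need a bound on the dual distance, which we prove directly.

\subsection{Technical overview}

Call two distinct words \emph{confusable} if their edit distance is at most $2t$. By the idea of \cite{xc,bwhv}, it is enough to find a sketch with a seed of $O(\log n)$ bits that, for most seeds, separates a typical word from \emph{all} words confusable with it. The seed then costs only $O(\log\log n)$ redundancy. Below we ignore factors $n^{O(\varepsilon)}$.

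Put $R=n^{\beta_t}$ and $N=n/R$. We cut the word into about $N$ blocks of length about $R$ at special substrings called markers. The sketch will take $N^{2t-1}R^{2t-2}=n^{2t-1}/R$ values.

Suppose first that two confusable words have the same markers. Then they differ in at most $2t$ blocks. Each block receives a weight in a field of size $K=R^{2t-3}$, and this weight detects up to $2t-2$ edits. We record the syndrome of the weights for a linear code of length $N=K^{\mu_t}$ and distance at least $2t+1$. The code has only $N^{2t-1}$ syndromes, a factor $K$ fewer than the extended BCH code. Words with equal syndromes can differ in only one block, and a further hash with $R^{2t-2}$ values excludes this case.

Now suppose that the markers differ. Our markers have the property that one edit cannot both destroy a marker and create one. Once the sketch includes the number of markers, at least \emph{two} edits must affect markers, and there are only about $N$ such edits. This leaves $N^2n^{2t-2}$ confusable words. We add to the syndrome a random vector for each marker. These vectors cancel in the first case, and they randomize the syndrome in the second. Thus one syndrome serves both cases.

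After this hashing, the expected number of collisions is polynomially smaller than the number of blocks. The collisions therefore form clusters of bounded size, and passing to a colliding word does not change the set of differences that occur nearby. The two words compute the same linear form that is nonzero on all these differences, and its value separates them. The same argument, applied to single positions in place of blocks, produces the weights.

\subsection{Discussion and open problems}

The statement one would most like to prove is that the packing coefficient $t$ is attainable. We do not prove this. For two edits, the optimal coefficient is now known to lie between $2$ and $8/3$. A natural intermediate target is $2t-2$, which would be optimal for $t=2$. Going below $2t-2$ for all $q$ would improve the best known bound for substitutions alone \cite{yek}.

Our saving over $n^{2t-1}$ equals the block length $R$, which is limited by the exponent $\mu_t$ in Lemma~\ref{lem:linear}. For $t=2$, the Hamming bound shows that this exponent cannot be lowered in that lemma. For $t\ge3$, the same lemma with a smaller $\mu_t$ would immediately give a larger $\beta_t$.

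Our encoder is not systematic, and the exponent in its running time is very large. Improving either feature at the same redundancy remains open.

\section{Preliminaries}

We fix $q,t\ge2$ and $\varepsilon>0$, and write $\mu=\mu_t$ and $\beta=\beta_t$. Implicit constants may depend on $q,t,\varepsilon$, except that those in $O_t$ depend only on $t$. The length $n$ is always sufficiently large.

A \emph{script} is a sequence of edits, and $\dE(z,z')$ is the length of a shortest script turning $z$ into $z'$. Equivalently, it is the least number of non-matching columns in an \emph{alignment}, which writes $z$ above $z'$ with gaps allowed. The \emph{position} of an edit refers to the word to which it is applied.

A word is \emph{$j$-repeat-free} if its substrings of length $j$ at different positions are different. The next lemma extends an observation of \cite{engad} from one edit to several. It is proved in Appendix~\ref{app:repeat}.

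\begin{lemma}[Long substrings determine their positions]\label{lem:repeat}
Let $x$ be $\ell_0$-repeat-free, let $z,z'$ be within distance $E$ of $x$, and put $\lambda=(2E+1)\ell_0$. Then $z$ is $\lambda$-repeat-free. If a word of length at least $\lambda$ occurs at position $i$ in $z$ and at position $i'$ in $z'$, then $|i-i'|\le2E$.
\end{lemma}

\subsection{Markers}

\begin{definition}[Marker]
Let $\sigma\ge2$ and $\ell\ge2\sigma+3$. A \emph{marker} is a word $0^\sigma w0^\sigma\in\cA^\ell$ whose \emph{core} $w$ begins and ends with a nonzero symbol, contains no $\floor{\sigma/2}$ consecutive zeros, and has symbol sum divisible by $q$. We write $M(z)$ for the set of markers that occur in $z$.
\end{definition}

\begin{lemma}[Markers under one edit]\label{lem:marker}
Two different occurrences of markers in a word start more than $\ell/2$ positions apart. If $\dE(z,z')=1$, then $M(z)\subseteq M(z')$ or $M(z')\subseteq M(z)$.
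\end{lemma}

The proof is a short case analysis, given in Appendix~\ref{app:marker}.

\subsection{A linear code}

\begin{lemma}[Parity-check columns]\label{lem:linear}
Let $F$ be a field of order $K$ and characteristic larger than $2t$. In time $K^{O_t(1)}$ one can construct a set $\Lambda$ of size $K^\mu$ and a map $\gamma:\Lambda\to F^{(2t-1)\mu}$ with the following properties.
\begin{enumerate}
\item[(a)] The images of any $2t$ distinct elements of $\Lambda$ are linearly independent over $F$.
\item[(b)] For $j\le2t-2$ and nonzero $e_1,\ldots,e_j\in F$, each vector equals $\sum_{i}e_i\gamma(a_i)$ for at most $(2t-2)!$ tuples $(a_1,\ldots,a_j)$ of distinct elements of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $t=2$. The polynomial $Q(X)=X^{K^2+1}-X^K-1$ has derivative $X^{K^2}$, so it has $K^2+1$ distinct roots, all nonzero. The conjugates $a_i=a^{K^i}$ of a root satisfy $a_{i+2}=(a_{i+1}+1)/a_i$. Hence
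\[
a_2=\frac{a_1+1}{a_0},\qquad a_3=\frac{a_0+a_1+1}{a_0a_1},\qquad a_4=\frac{a_0+1}{a_1},\qquad a_5=a_0,
\]
and every root lies in $\F_{K^5}$. Let $\Lambda$ consist of $K^2$ roots, and put $\gamma(a)=(1,a)\in F\times\F_{K^5}\cong F^6$.

For (a), we show that any four roots are affinely independent over $F$. Write $y^\tau=y^{K^2}$. If $a$, $a+y$ and $a+z$ are distinct roots, then for $c,c'\in F$,
\[
Q(a+cy+c'z)=(c^2-c)\,yy^\tau+cc'(yz^\tau+zy^\tau)+(c'^2-c')\,zz^\tau.
\]
Taking $c'=0$ shows that no three roots are collinear. Thus $\omega=z/y\notin F$, and a fourth root in this plane would have $cc'\ne0$. Dividing by $yy^\tau$ would then give
\[
A_0+A_1(\omega+\omega^\tau)+A_2\,\omega\omega^\tau=0,\qquad A_0,A_1,A_2\in F,\quad A_1\ne0.
\]
Apply $\tau$ and subtract, to get $(\omega^{\tau^2}-\omega)(A_1+A_2\omega^\tau)=0$. The second factor is nonzero because $A_1\ne0$ and $\omega^\tau\notin F$. So $\omega\in\F_{K^4}\cap\F_{K^5}=F$, a contradiction. This proves (a). By (a), two tuples in (b) with the same sum have the same set of entries, which proves (b).

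For $t\ge3$, take $\Lambda=\F_{K^\mu}$. We use \cite[Theorem~5]{yd} with distance $2t+1$. It states that if $\mu>(2t-2)!$ is prime and the characteristic exceeds $2t-2$, then (a) holds for
\[
\gamma(a)=\bigl(1,a,a^2,\ldots,a^{2t-2},\Phi(a)\bigr),
\]
where $\Phi:\Lambda\to F^{\ceil{\mu/(2t-1)}}$ is an explicit linear embedding followed by a field norm. These vectors have $1+(2t-2)\mu+\ceil{\mu/(2t-1)}\le(2t-1)\mu$ coordinates over $F$, and we pad them with zeros. In (b), the sums $\sum_ie_ia_i^r$ are prescribed for $1\le r\le j$. The Jacobian determinant of this system is $j!\prod_ie_i\prod_{i<i'}(a_{i'}-a_i)\ne0$. Each solution with distinct entries is therefore isolated, and B\'ezout's theorem allows at most $j!$ of them.
\end{proof}

\subsection{Local colors}

Let $P$ be a prime, $\cI$ a finite ordered set, and $D\ge2$ an integer. Let $\Gamma$ be a graph in which each vertex $z$ carries a vector $\varphi(z)\in\F_P^{\cI}$. The \emph{difference} of a step from $y$ to $y'$ is $\varphi(y')-\varphi(y)$. Let $\cD_j(z)$ be the set of differences of the steps in walks of length at most $j$ starting at $z$.

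\begin{definition}[Local color]\label{def:color}
Define a linear form $\chi_z$ on $\F_P^{\cI}$ by choosing its coefficients in order. At each coordinate, take the least coefficient that makes $\chi_z(\Delta)\ne0$ for all $\Delta\in\cD_D(z)$ whose last nonzero entry is at that coordinate, or take $0$ if there is none. The \emph{local color} of $z$ is $\chi_z(\varphi(z))\in\F_P$.
\end{definition}

\begin{lemma}[Stable differences]\label{lem:color}
Suppose that $\cD_{D-1}(x)=\cD_{D+1}(x)$, that this set does not contain $0$, and that each coordinate is nonzero in fewer than $P$ of its members. Then no neighbor of $x$ has the same local color as $x$.
\end{lemma}

\begin{proof}
A neighbor $x'$ satisfies $\cD_{D-1}(x)\subseteq\cD_D(x')\subseteq\cD_{D+1}(x)$. Thus $\cD_D(x')=\cD_D(x)$ and $\chi_{x'}=\chi_x$. Each difference forbids one value of one coefficient, so a valid coefficient always exists. Hence $\chi_x(\varphi(x')-\varphi(x))\ne0$.
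\end{proof}

\section{The sketch}\label{sec:sketch}

\paragraph{Parameters.}
Let $b\ge2$ be an integer, to be chosen in terms of $t$ and $\varepsilon$. Then $\nu=b/\beta$ is an integer. Let $P$ be the least prime with $P^\nu\ge n$, and set
\begin{gather*}
R=P^b,\qquad N=P^{\nu-b}=R^{(2t-3)\mu},\qquad S=RP^2,\\
r_0=\nu(2\nu+2),\qquad D=2^{r_0},\qquad E=4tD^3,\\
\ell_0=\ceil{3\log_2n},\qquad\lambda=(2E+1)\ell_0,\qquad\ell=(2t+1)\lambda,\qquad\sigma=\floor{\tfrac12\log_qR}.
\end{gather*}
Thus $r_0,D,E$ are constants, $\ell=\Theta(\log n)$, and $S\le n\le NR=O(n)$. We apply Lemma~\ref{lem:linear} to the field $F$ of order $K=R^{2t-3}P^{10t+1}$. The elements of $\Lambda$ are called \emph{labels}, and
\begin{equation}\label{eq:labels}
|\Lambda|=NP^{(10t+1)\mu}.
\end{equation}

\begin{definition}[Regular word]
Let $x$ have length at most $n$. A position is \emph{exposed} if a marker starts there in some word within distance $E$ of $x$. The word $x$ is \emph{regular} if
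\begin{enumerate}
\item[(R1)] it is $\ell_0$-repeat-free;
\item[(R2)] each of its substrings of length $RP$ contains a marker;
\item[(R3)] any $R$ consecutive positions include at most $P$ exposed ones.
\end{enumerate}
\end{definition}

\begin{lemma}[Masks]\label{lem:mask}
One can construct in polynomial time a list of masks in $\cA^n$ with the following property. For every $m\le n$ and $x\in\cA^m$, adding the first $m$ symbols of a uniformly chosen mask to $x$ modulo $q$ gives a regular word with probability $1-o(1)$.
\end{lemma}

The proof uses bounded independence and is in Appendix~\ref{app:mask}. Here and below, the $o(1)$ terms are uniform in $x$ and $m$.

\subsection{Blocks and spectra}

A \emph{tag} is a marker or the special symbol $*$. A \emph{system} $Y=(Y_g)_g$ is a family of words indexed by a set of tags, and its \emph{size} is $\sum_g(|Y_g|+1)$. An edit of a system is an edit of one of its words. The distance between two systems with the same tags is thus $\sum_g\dE(Y_g,Y'_g)$.

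Let $\#$ be a new symbol. Let $\cI$ be the set of pairs $(g,w)$ in which $g$ is a tag and $w\ne\#^\ell$ is a word of length $\ell$ over $\cA\cup\{\#\}$. Note that $|\cI|=n^{O(1)}$. The \emph{spectrum} $\varphi(Y)\in\F_P^{\cI}$ counts at coordinate $(g,w)$ the occurrences of $w$ in $\#^{\ell-1}Y_g\#^{\ell-1}$. The entry is $0$ if $g$ is not a tag of $Y$.

Suppose that the words of $Y$ are $\lambda$-repeat-free. Then in each padded word, no substring of length $\ell-1$ other than $\#^{\ell-1}$ is repeated. So $\varphi(Y)$ is a $0/1$ vector, and each $Y_g$ can be read from it by following overlaps from the left.

Let $z$ be a word in which no marker occurs twice. Cut $z$ just before the start of every marker. The resulting pieces are its \emph{blocks}. The first block, which may be empty, has tag $*$, and every other block is tagged by the marker that starts at its first position. The blocks form a system $(z_g)_g$, whose spectrum we denote by $\varphi(z)$. A tag is \emph{changed} between $z$ and $z'$ if it belongs to only one of them, or if its two blocks differ.

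\begin{lemma}[Blocks near a regular word]\label{lem:blocks}
Let $z,z'$ be within distance $E$ of a regular word.
\begin{enumerate}
\item[(a)] No marker occurs twice in $z$, the blocks of $z$ have length $O(RP)$, and $\varphi(z)$ is a $0/1$ vector. If $\varphi(z)=\varphi(z')$, then $z=z'$.
\item[(b)] If $\dE(z,z')\le2t$ and $M(z)=M(z')$, then $\sum_g\dE(z_g,z'_g)\le\dE(z,z')$.
\end{enumerate}
Moreover, at most $10t$ tags are changed between any two confusable words without repeated markers.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:repeat}, $z$ is $\lambda$-repeat-free. Each of its substrings of length $(E+1)(RP+1)$ contains $RP$ consecutive unedited symbols of the regular word, and hence a marker. The markers common to $z$ and $z'$ appear in the same order, since they start more than $\ell/2$ apart and their positions in the two words differ by at most $2E$. As the spectrum determines each block, (a) follows.

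For (b), write $z=AgB$ and $z'=A'gB'$, where $g$ is the first marker. Split $g$ into $2t+1$ pieces of length $\lambda$. In an optimal alignment one piece is matched without any edit, necessarily to its unique occurrence in $z'$. The alignment thus splits at the same point of $g$ in both words. Edit distance is unaffected by a common prefix or suffix, so
\[
\dE(z,z')=\dE(A,A')+\dE(gB,gB').
\]
Now repeat the argument for $gB$, $gB'$ and the next marker.

For the last claim, consider one edit. By Lemma~\ref{lem:marker}, it lies in at most two marker occurrences of the old word and at most two of the new word. Apart from these four tags, it can change only the tag of the last marker lying wholly before it, or $*$ if there is none. So each edit changes at most five tags.
\end{proof}

\subsection{Definition of the sketch}

Let $V_1,V_2$ be vector spaces over $\F_P$ with
\[
|V_1|=R^{2t-3}P^{10t},\qquad |V_2|=R^{2t-2}P^{10t},
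\]
and identify $V_1\times\F_P$ with the additive group of $F$. The sketch depends on four \emph{tables}:
\begin{itemize}
\item linear maps $h_1:\F_P^{\cI}\to V_1$ and $h_2:\F_P^{\cI}\to V_2$;
\item a label $\alpha(g)\in\Lambda$ for each tag $g$;
\item a vector $u(g)\in F^{(2t-1)\mu}$ for each marker $g$.
\end{itemize}
For now these are independent and uniformly random. We shorten the seed in Section~\ref{sec:separation}.

\paragraph{The inner graphs.}
For a linear map $h$ on $\F_P^{\cI}$ and an integer $d$, the \emph{inner graph} $\Gamma(h,d)$ has the systems as vertices. It joins distinct systems $Y,Y'$ that have the same tags, are within distance $d$, and satisfy $h(\varphi(Y))=h(\varphi(Y'))$. Let $c_1$ and $c_2$ be the local colors in $\Gamma(h_1,2t-2)$ and $\Gamma((h_1,h_2),2t)$, respectively.

For a word $z$ without repeated markers, let $z^{(a)}$ be the system of those blocks whose tags have label $a$. Define the \emph{weight} of $a$ and the \emph{marker sum} by
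\[
w_a(z)=\bigl(h_1(\varphi(z^{(a)})),\,c_1(z^{(a)})\bigr)\in F,\qquad U(z)=\sum_{g\in M(z)}u(g).
\]
A label $a$ is \emph{light} for a pair $z,z'$ if $z^{(a)}$ and $z'^{(a)}$ have the same tags and their distance is between $1$ and $2t-2$.

\paragraph{The outer graph.}
The vertices of the \emph{outer graph} are the words without repeated markers. Two confusable words $z,z'$, with set of changed tags $T$, are adjacent if the following hold.
\begin{enumerate}
\item[(A1)] $M(z)\ne M(z')$ and $|M(z)|=|M(z')|$.
\item[(A2)] $h_2(\varphi(z))=h_2(\varphi(z'))$.
\item[(A3)] There are $\zeta_a\in\F_P$, for $a\in\alpha(T)$, such that the elements
\[
e_a=\bigl(h_1(\varphi(z'^{(a)})-\varphi(z^{(a)})),\,\zeta_a\bigr)\in F
\]
are nonzero for all light labels and satisfy $\sum_{a\in\alpha(T)}e_a\gamma(a)+U(z')-U(z)=0$.
\end{enumerate}
These conditions are symmetric in $z$ and $z'$. The free values $\zeta_a$ stand in for differences of $c_1$. This makes all three conditions depend only on the changed tags and their old and new blocks. Let $c$ be the local color in the outer graph.

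\begin{construction}\label{con:sketch}
For a word $z$ without repeated markers, define
\[
H(z)=\Bigl(|M(z)|\bmod P,\quad h_2(\varphi(z)),\quad \sum_{a\in\Lambda}w_a(z)\gamma(a)+U(z),\quad\sum_{a\in\Lambda}c_2(z^{(a)}),\quad c(z)\Bigr).
\]
For all other words put $H(z)=0$.
\end{construction}

By \eqref{eq:labels}, $H$ takes values in a set $\cH$ of size
\[
|\cH|=P^3|V_2||\Lambda|^{2t-1}=N^{2t-1}R^{2t-2}P^{O_t(1)}=O\bigl(n^{2t-1-\beta+O_t(1/b)}\bigr).
\]
We fix $b$ so large that
\begin{equation}\label{eq:size}
|\cH|\le n^{2t-1-\beta+\varepsilon/2}.
\end{equation}

\begin{remark}[Complexity]\label{rem:time}
The fields and tables have polynomial size. A word of length $O(n)$, or a system of size $O(n)$, has $O(n^{2t})$ candidate neighbors. Condition (A3) is tested by trying at most $P^{10t}$ choices of $(\zeta_a)$. A local color requires only the walks of the constant length $D$ and one pass over $\cI$. Hence $H$ is computable from the tables in polynomial time on all words of length at most $n$.
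\end{remark}

\subsection{Connected walks}

We analyze both kinds of graph together, starting from a \emph{base} vertex. In the \emph{inner case}, the base is a system of size at most $S$ whose words are $\ell_0$-repeat-free, and we put $\rho=4\ell$. In the \emph{outer case}, the base is a regular word, and we put $\rho=S$. In both cases, $\varphi$ is injective and $0/1$-valued on the vertices within distance $E$ of the base.

\begin{definition}[Trails and sites]
A \emph{trail} is a sequence of vertices $z_0,\ldots,z_p$, where $z_0$ is the base, $p\le2D^3$, and consecutive vertices are distinct and within distance $2t$. Each step comes with a shortest script. The trail is a \emph{walk} if consecutive vertices are adjacent.

Two edits are \emph{linked} if their positions differ by at most $\rho$ and, in the inner case, they act on words with the same tag. The \emph{sites} of a trail are the connected components of its edits under this relation. Join two sites when some step has edits in both. The trail is \emph{connected} if this graph on the sites is connected. It is \emph{large} if it visits at least $D$ distinct vertices.
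\end{definition}

A trail has at most $E$ edits, so the positions in a site differ by at most $E\rho$. Of these notions, only that of being a walk depends on the tables.

\begin{lemma}[Locality]\label{lem:local}
The following hold for every trail.
\begin{enumerate}
\item[(a)] Two edits that change a common coordinate of $\varphi$ are linked. In the outer case, so are two edits that change a common tag.
\item[(b)] The difference of a step is a sum of nonzero terms, one for each site that the step touches. The term of a site, and in the outer case the changes of blocks there, are obtained by applying only the edits of the step at that site.
\item[(c)] If the trail is a walk, then the steps in one component of the graph on the sites form by themselves a walk from the base, with the same differences.
\end{enumerate}
\end{lemma}

\begin{proof}
In the inner case, an edit changes only the counts of substrings that start within $\ell$ positions of it. The position of such a substring varies by at most $2E$ along the trail. This follows from Lemma~\ref{lem:repeat}, or from the padding if the substring contains $\#$. In the outer case, an edit changes only tags whose blocks start within $O(RP)$ positions of it, and the position of a tag again varies by at most $2E$. This proves (a).

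The position of an edit is within $E$ of the place in the base where it acts. Consecutive sites in a word are therefore separated by a substring of the base, of length at least $\rho-2E-1$, that no edit touches. In the inner case, this substring is longer than $\ell$, so no window of length $\ell$ meets both sites. In the outer case, it contains a marker by (R2). The blocks before this marker do not depend on what follows the marker, and the remaining blocks do not depend on what precedes it.

Thus the windows or blocks that a step removes and creates at a site are determined by the edits of that site alone. This gives the decomposition in (b). It also gives (c), because adjacency depends only on these changes and on the existence of a short script. If a term in (b) were zero, then by injectivity of $\varphi$ the edits of the step at that site would have no effect, and its script would not be shortest.
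\end{proof}

\begin{lemma}[Proper local colors]\label{lem:proper}
If no large connected walk starts at the base, then the local color of the base differs from that of each of its neighbors.
\end{lemma}

\begin{proof}
We check the hypotheses of Lemma~\ref{lem:color} at the base $z_0$. Let $\Delta\in\cD_{D+1}(z_0)$. It is nonzero because $\varphi$ is injective. Take a shortest walk from $z_0$ whose last step has difference $\Delta$. This walk is connected by Lemma~\ref{lem:local}(c), and its vertices before the last one are distinct. Since it is not large, it has at most $D-1$ steps. Hence $\cD_{D+1}(z_0)=\cD_{D-1}(z_0)$.

Suppose that $D^2$ members of this set are nonzero at one coordinate. Traverse their shortest walks one after another, returning to $z_0$ each time along the reversed scripts. The result is a walk of length at most $2D^3$. It is connected, since each constituent walk is connected and any two contain linked edits by Lemma~\ref{lem:local}(a). It has at least $D^2$ distinct differences, so it is large, a contradiction. Each coordinate is therefore nonzero in fewer than $D^2<P$ members.
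\end{proof}

\subsection{Counting large connected walks}

We count trails as vertex sequences, fixing for each sequence one choice of scripts that makes it connected. Let $v$ be the number of sites and $r$ the rank of the differences over $\F_P$. Both are bounded by constants. We use two observations.

First, an affine subspace of dimension $r$ contains at most $2^r$ vectors with $0/1$ entries, since it projects injectively onto some $r$ coordinates. So a large trail has $r\ge r_0$. For the same reason, given the earlier vertices, there are only $O(1)$ choices for a step whose difference lies in the span of the earlier differences.

Second, a connected trail can be \emph{explored} as follows. Declare one site old. While some site is not old, select a step that touches both an old site and another site. Call its other sites \emph{new} for this step, and then declare them old. The steps need not be selected in their order along the trail. Altogether, the selected steps have $v-1$ new sites.

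\begin{lemma}[Inner walks]\label{lem:inner}
Let $2\le d\le2t$, and let $h$ be a uniformly random linear map into a space of size at least $S^{d-1}P$. For any base in the inner case, the expected number of large connected walks in $\Gamma(h,d)$ is $o(n^{-2\nu})$.
\end{lemma}

\begin{proof}
Consider a large connected trail with at most $d$ edits in each step. By Lemma~\ref{lem:local}(a,b), the difference of each selected step is nonzero at a coordinate where those of the previously selected steps vanish. So at most $r$ steps are selected. Each has at most $d-1$ new sites, and hence $v\le1+(d-1)r$.

There are $O(S^v)$ ways to choose a tag and a position for each site. After that, each edit has $O(\ell)$ possibilities. A given trail is a walk with probability at most $(S^{d-1}P)^{-r}$. The expected number of walks with given $v$ and $r$ is thus at most
\[
S^v\ell^{O(1)}(S^{d-1}P)^{-r}\le S\ell^{O(1)}P^{-r_0}\le n^{-2\nu-1}\ell^{O(1)}.\qedhere
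\]
\end{proof}

The lemma applies to both of our inner graphs, since $|V_1|\ge S^{2t-3}P$ and $|V_1||V_2|\ge S^{2t-1}P$ for $t\ge2$.

\begin{lemma}[Outer walks]\label{lem:outer}
For any regular base word, the expected number of large connected walks in the outer graph is $o(1)$.
\end{lemma}

\begin{proof}
Fix $v$ and $r\ge r_0$. We need only consider connected trails in which every step satisfies (A1).

\emph{The number of trails.}
Each site lies in an interval of length $O(S)$ that starts at a multiple of $R$. There are $O(N^v)$ choices for these intervals, and they offer $O(S)$ possibilities for each edit. An edit that changes the marker set lies within $\ell$ of an exposed position. By (R3), it has only $O(P^3\ell)=O(P^4)$ possibilities.

By (A1) and Lemma~\ref{lem:marker}, at least two edits in each step change the marker set. Each step therefore has $O(S^{2t-2}P^8)$ possibilities, and all but $r$ steps have $O(1)$. The number of trails is
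\begin{equation}\label{eq:count}
O\bigl(N^v(R^{2t-2}P^{4t+4})^r\bigr).
\end{equation}

\emph{The probability of (A3).}
Fix a trail and explore it. Consider a selected step with $j$ new sites, where $1\le j\le2t-1$. Let $T'$ be the set of tags that it changes at the new sites. By Lemma~\ref{lem:local}(a,b), we have $|T'|\ge j$, and no previously selected step changes a tag in $T'$. Condition on $h_1$ and on the values of $\alpha$ and $u$ outside $T'$. This decides (A3) for the previously selected steps. We claim that the present step satisfies (A3) with conditional probability
\begin{equation}\label{eq:step}
O(P^{10t}|\Lambda|^{-j})=O(N^{-j}).
\end{equation}

Suppose first that the step creates or destroys a marker $g$ at a new site. Then $u(g)$ appears in the equation of (A3) with coefficient $\pm1$. Fix everything except $u(g)$. Each of the at most $P^{10t}$ choices of $(\zeta_a)$ allows one of the $|\Lambda|^{2t-1}$ values of $u(g)$. This gives \eqref{eq:step}.

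Suppose next that the step leaves the marker set unchanged at every new site. Then its edits at the old sites change the marker set and preserve its size, so there are at least two of them. At most $2t-2$ edits remain for the new sites. Apply Lemma~\ref{lem:blocks}(b) to these edits alone. It shows that the distances between the old and new blocks with tags in $T'$ sum to at most $2t-2$. In particular, $|T'|\le2t-2$.

Call a label in $\alpha(T')$ \emph{fresh} if no changed tag outside $T'$ has that label. By the previous paragraph, every fresh label is light. We count the assignments of labels to $T'$ that satisfy (A3). There are $O(1)$ ways to decide which tags receive non-fresh labels, to choose those labels, and to partition the remaining tags into groups that share a fresh label. There are then at most $P^{10t}$ ways to choose a value $\zeta$ for each group and each non-fresh label.

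These choices fix all the coefficients $e_a$, and (A3) requires the coefficients of the groups to be nonzero. By Lemma~\ref{lem:linear}(b), at most $(2t-2)!$ choices of the fresh labels solve the equation. So $O(P^{10t})$ of the $|\Lambda|^{|T'|}$ assignments satisfy (A3), and \eqref{eq:step} holds in this case too.

\emph{Conclusion.}
Multiplying \eqref{eq:step} over the selected steps shows that (A3) holds along the trail with probability $O(N^{1-v})$. Independently, (A2) holds along the trail with probability $|V_2|^{-r}$. By \eqref{eq:count}, the expected number of walks with given $v$ and $r$ is
\[
O\left(N^v\cdot N^{1-v}\cdot\Bigl(\frac{R^{2t-2}P^{4t+4}}{R^{2t-2}P^{10t}}\Bigr)^{r}\right)=O(NP^{-r_0})=o(1).\qedhere
\]
\end{proof}

\subsection{Separation with a short seed}\label{sec:separation}

\begin{lemma}[Separation]\label{lem:separation}
One can construct in polynomial time a list of choices of the tables with the following property. For every regular word $x$, all but an $o(1)$ fraction of the choices satisfy $H(x')\ne H(x)$ for every $x'$ confusable with $x$.
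\end{lemma}

\begin{proof}
Consider the following conditions on the tables.
\begin{enumerate}
\item[(B1)] No label is given to more than $2\nu$ tags of $x$.
\item[(B2)] No system formed by at most $2\nu$ blocks of $x$ is the base of a large connected walk in either inner graph.
\item[(B3)] The word $x$ is not the base of a large connected walk in the outer graph.
\end{enumerate}
The systems in (B2) have size $O(RP)\le S$, so they are valid bases.

\emph{The conditions imply separation.}
Assume (B1)--(B3), and suppose that $H(x')=H(x)$ for some $x'$ confusable with $x$. Put $e_a=w_a(x')-w_a(x)$. This is zero unless $a$ is the label of a changed tag, and the third entry of $H$ gives
\begin{equation}\label{eq:syndrome}
\sum_ae_a\gamma(a)+U(x')-U(x)=0.
\end{equation}
If $a$ is light, then $e_a\ne0$. Indeed, either $h_1$ separates the spectra of $x^{(a)}$ and $x'^{(a)}$, or these systems are adjacent in $\Gamma(h_1,2t-2)$ and $c_1$ separates them by Lemma~\ref{lem:proper}.

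Suppose that $M(x')=M(x)$. By Lemma~\ref{lem:blocks}(b), the distances between $x^{(a)}$ and $x'^{(a)}$ sum to at most $2t$. The marker sums in \eqref{eq:syndrome} cancel, so Lemma~\ref{lem:linear}(a) gives $e_a=0$ for all $a$. No label is light, and thus every nonzero distance is at least $2t-1$. Since $2(2t-1)>2t$, exactly one label $a$ has $x^{(a)}\ne x'^{(a)}$. These two systems are adjacent in $\Gamma((h_1,h_2),2t)$, by $e_a=0$ and the second entry of $H$. By the fourth entry they have the same color $c_2$. This contradicts Lemma~\ref{lem:proper}.

Suppose that $M(x')\ne M(x)$. The sizes of these sets differ by at most $10t<P$, so the first entry of $H$ gives (A1). The second entry gives (A2), and \eqref{eq:syndrome} gives (A3). Thus $x$ and $x'$ are adjacent in the outer graph and have the same color $c$. This again contradicts Lemma~\ref{lem:proper}.

\emph{Uniform tables.}
By (R3), $x$ has at most $NP+1\le|\Lambda|/P$ tags. The expected number of sets of $2\nu+1$ tags with a common label is at most $(NP+1)P^{-2\nu}=o(1)$. There are $O(n^{2\nu})$ systems in (B2). By Lemmas~\ref{lem:inner} and~\ref{lem:outer}, the expected number of walks violating (B2) or (B3) is also $o(1)$.

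Identify $\Lambda$ with a vector space over $\F_P$, and write the tables as one vector $\xi\in\F_P^W$, where $W=n^{O(1)}$. We have covered the failure of (B1)--(B3) by polynomially many events, one for each set of tags or trail, whose probabilities sum to $o(1)$. Each event is determined by at most $j$ linear forms in $\xi$, for a constant $j$. Indeed, it involves $O(1)$ values of $h_1,h_2,\alpha,u$ at fixed arguments, and each value has $O(1)$ coordinates over $\F_P$. For (A3), the arguments of $h_1$ can be taken to be the changes in the spectra of the individual blocks.

\emph{A short seed.}
We use the powering generator of \cite{aghp}. Let $e$ be a constant, choose $\theta,\eta\in\F_{P^e}$ uniformly, and put $\xi_i=\Tr(\theta\eta^i)$ for $0\le i<W$, where $\Tr$ is the trace to $\F_P$. A linear form in $\xi$ then equals $\Tr(\theta f(\eta))$, where $f\in\F_P[X]$ has the coefficients of the form.

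Given at most $j$ independent forms, the corresponding values $f(\eta)$ are linearly independent over $\F_P$ except with probability at most $P^jW/P^e$. When they are independent, the forms are jointly uniform over the choice of $\theta$. Hence the probability of each event grows by at most $P^jW/P^e$. For a large enough constant $e$ the total is still $o(1)$. The list has $P^{2e}=n^{O(1)}$ entries.
\end{proof}

\section{The edit code}\label{sec:code}

We now turn the sketch into a code by the method of \cite{xc,bwhv}. A \emph{seed} $s$ consists of a mask from Lemma~\ref{lem:mask} and a choice of tables from Lemma~\ref{lem:separation}. Let $\Sigma$ be the ordered set of seeds, so that $|\Sigma|=n^{O(1)}$. Write $H_s$ for the sketch defined by $s$, and $x^s$ for the result of adding its mask to a word $x\in\cA^m$.

The seed $s$ is \emph{good} for $x$ if $H_s(z)\ne H_s(x^s)$ for every $z\in\cA^m$ confusable with $x^s$. By Lemmas~\ref{lem:mask} and~\ref{lem:separation}, at least half of the seeds are good for each $x$ of length at most $n$. By Remark~\ref{rem:time}, goodness can be tested in polynomial time.

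\subsection{Encoding and redundancy}

At most $(2q(L+2t+1))^{2t}$ words lie within distance $2t$ of a word of length $L$. Let $L$ be the least positive integer with
\[
q^L\ge|\Sigma||\cH|\,(2q(L+2t+1))^{2t}.
\]
Then $L=\log_q(|\Sigma||\cH|)+O(\log\log n)$. Greedy selection in $\cA^L$ gives, in polynomial time, a map $G:\Sigma\times\cH\to\cA^L$ under which different inputs have images at distance more than $2t$. Let $J$ be the largest power of $q$ not exceeding $|\Sigma|/2$, and put
\[
m=n-L,\qquad k=m+\log_qJ.
\]

\begin{construction}\label{con:code}
Read a message in $\cA^k$ as a pair $(x,j)$ with $x\in\cA^m$ and $1\le j\le J$. Let $s$ be the $j$-th good seed for $x$. The codeword $C(x,j)$ is $x^s$ followed by $G(s,H_s(x^s))$.
\end{construction}

The encoder finds $s$ by scanning $\Sigma$, so it runs in polynomial time. By \eqref{eq:size},
\begin{equation}\label{eq:redundancy}
n-k=L-\log_qJ=\log_q|\cH|+O(\log\log n)\le(2t-1-\beta+\varepsilon)\log_qn.
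\end{equation}

\subsection{Decoding and correctness}

\begin{lemma}[Distance]\label{lem:distance}
The codewords of different messages are at edit distance more than $2t$.
\end{lemma}

\begin{proof}
Suppose that the codewords $zy$ and $z'y'$, with $|z|=|z'|=m$, are within distance $2t$. We first show that their prefixes and their suffixes are also within distance $2t$, as in \cite{xc}. Cutting an optimal alignment after $z$ gives $z'y'=AB$ with $\dE(z,A)+\dE(y,B)\le2t$. Then
\[
\dE(A,z')=\bigl||A|-m\bigr|=\bigl||B|-L\bigr|\le\dE(y,B),
\]
so $\dE(z,z')\le2t$. Symmetrically, $\dE(y,y')\le2t$.

By the choice of $G$, the two codewords have the same seed $s$, and $H_s(z)=H_s(z')$. Since $s$ is good, $z=z'$. Removing the mask gives the same word $x$, and the rank of $s$ among the good seeds for $x$ gives the same $j$.
\end{proof}

The decoder lists the $O(n^t)$ words of length $n$ within distance $t$ of the received word. For each of them, it looks up the suffix in the table of $G$ to find $s$, removes the mask to find $x$, and computes the rank $j$ of $s$ among the good seeds for $x$. It returns $(x,j)$ if these steps succeed, $j\le J$, and $C(x,j)$ equals the listed word. This takes polynomial time. If at most $t$ edits occurred, the transmitted codeword passes the test, and by Lemma~\ref{lem:distance} no other word does. Together with \eqref{eq:redundancy}, this proves Theorem~\ref{thm:main}.

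\appendix

\section{Proof of Lemma~\ref{lem:repeat}}\label{app:repeat}

Fix optimal alignments of $z$ and of $z'$ with $x$, using the same alignment twice if $z=z'$. Split the first $\lambda$ symbols of the common substring into $2E+1$ pieces of length $\ell_0$. Each non-matching column disturbs at most one piece. So some piece is an unedited copy of a substring of $x$ in both alignments. Since $x$ is $\ell_0$-repeat-free, both copies come from the same position of $x$. Each alignment shifts positions by at most $E$, and hence $|i-i'|\le2E$. If $z=z'$, the two copies coincide, and hence $i=i'$.\qed

\section{Proof of Lemma~\ref{lem:marker}}\label{app:marker}

Consider two marker occurrences in one word. The $\sigma$ leading zeros of the later one cannot lie inside the earlier core, and they cannot include either end of that core. They therefore come after it, so the starts differ by at least $\ell-\sigma>\ell/2$.

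Now align $z$ above $z'$ with a single non-matching column $e$. Suppose that
\[
f=0^\sigma w0^\sigma\in M(z)\setminus M(z'),\qquad f'=0^\sigma w'0^\sigma\in M(z')\setminus M(z),
\]
and fix an occurrence of each. The interval of columns spanned by either occurrence contains $e$, since otherwise that marker would occur in both words. Let $[i,j]$ and $[i',j']$ be the intervals of columns spanned by $w$ and $w'$.

\emph{Disjoint intervals.}
By symmetry assume $j<i'$. If $e\le j$, then $e$ lies within the span of the leading zeros of $f'$, so $i'\le e+\sigma\le j+\sigma$. The matching column $i'$ then holds both a trailing zero of $f$ and the nonzero first symbol of $w'$, which is impossible. The case $e\ge i'$ is symmetric.

If $j<e<i'$, then $f$ shows that the columns between $j$ and $e$ hold zeros, and $f'$ shows the same for the symbols of $z'$ in columns $e,\ldots,i'-1$. So all symbols of $z'$ strictly between columns $j$ and $i'$ are zero. There are at least $\sigma$ of them, because the leading zeros of $f'$ cannot include column $j$. All columns up to $j$ match, so $f$ occurs in $z'$, a contradiction.

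\emph{Intersecting intervals.}
Suppose that $i<i'$ and $e\ne i$. Then $z'$ has a nonzero symbol in column $i$, so the leading zeros of $f'$ lie strictly between columns $i$ and $i'\le j$. Only column $e$ can interrupt them in the row of $z$. Thus $w$ contains $\floor{\sigma/2}$ consecutive zeros, a contradiction.

By symmetry, $i\ne i'$ implies $e=\min(i,i')$, and $j\ne j'$ implies $e=\max(j,j')$. At most one of these can happen. If one does, then one core is a proper prefix or suffix of the other, although they have equal lengths. Hence $[i,j]=[i',j']$. An insertion or deletion in this interval would give the cores different lengths, and a substitution would give them different sums modulo $q$. So $e\notin[i,j]$ and $f=f'$, a contradiction.\qed

\section{Proof of Lemma~\ref{lem:mask}}\label{app:mask}

Put $\kappa=4\nu$. Form the mask by concatenating $\ceil{n/\ell}$ \emph{slots} that are $2\kappa$-wise independent and uniform in $\cA^\ell$, and truncating to length $n$. To obtain the slots, identify $\cA^\ell$ with the product of the fields $\F_{p^{e\ell}}$ over the prime powers $p^e$ in the factorization of $q$. In each field, evaluate an independent random polynomial of degree less than $2\kappa$ at distinct points. This is possible because $2^\ell\ge n$. The list has $q^{2\kappa\ell}=n^{O(1)}$ masks. In the masked word $y$, the symbols of any $2\kappa$ slots are independent and uniform.

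A uniform word of length $\ell-2\sigma$ has nonzero ends and sum divisible by $q$ with probability at least $1/(4q)$. It has $\floor{\sigma/2}$ consecutive zeros with probability at most $\ell q^{-\floor{\sigma/2}}=o(1)$. The markers therefore make up a fraction $\Theta(q^{-2\sigma})=\Theta(1/R)$ of $\cA^\ell$.

\emph{Condition (R1).}
Two windows of length $\ell_0$ at different positions meet at most four slots. Whether or not they overlap, they agree with probability $q^{-\ell_0}\le n^{-3}$. There are at most $n^2$ pairs of windows.

\emph{Condition (R2).}
In an interval of length $RP$, let $X$ count the complete slots that are markers. Its mean is $\bar X=\Omega(P/\ell)$. As $X$ is a sum of $\kappa$-wise independent indicators and $\kappa$ is even, its $\kappa$-th central moment is $O(\bar X^{\kappa/2})$. Hence
\[
\Pr[X=0]=O(\bar X^{-\kappa/2})\le n^{-2}\ell^{O(1)}.
\]
There are at most $n$ such intervals.

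\emph{Condition (R3).}
At most $E$ exposed positions $i$ have $i+\ell-1>m$. At any other exposed position, the length-$\ell$ window of $y$ is within distance $3E$ of a marker. Indeed, the marker is within distance $E$ of a substring of $y$ whose ends are within $E$ of the ends of the window. Call a window within distance $3E$ of a marker \emph{close}. A given window is close with probability at most $\ell^{O(1)}/R$.

If $R$ consecutive positions include more than $P$ exposed ones, then at least $(P-E)/(2\ell)$ close windows start there in a single residue class modulo $2\ell$. Windows in one class meet disjoint sets of at most two slots each, so they are $\kappa$-wise independent. For a fixed interval and class, the expected number of $\kappa$-sets of close windows is thus at most $R^\kappa(\ell^{O(1)}/R)^\kappa=\ell^{O(1)}$. By Markov's inequality, there are $(P-E)/(2\ell)$ or more close windows with probability at most $\ell^{O(1)}P^{-\kappa}\le n^{-4}\ell^{O(1)}$. A union bound over the intervals and classes completes the proof.\qed

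\end{document}
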